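\documentclass[10pt,a4paper]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{a4wide}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{dfn}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\tH}{\widetilde{H}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Ch}{Char}

\begin{document}
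\title{Congruence quotients of Hermitian symmetric spaces\\ which are not topological expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Congruence quotients of buildings and of symmetric spaces are a main source of bounded degree complexes with Gromov's overlap property.
We show that for compact complex hyperbolic manifolds of the simplest type, and for compact orthogonal Shimura varieties, this property fails above the middle dimension.
In complex dimension $d\geq 3$, deep congruence covers admit continuous maps to $\R^{d+2}$ all of whose fibres meet an arbitrarily small fraction of the simplices.
The main step is a Lefschetz theorem for unions of special divisors of arbitrarily small relative volume.
\end{abstract}

\section{Introduction}
We study the following notion, which goes back to Gromov \cite{G}.

\begin{dfn}
Let $X$ be a finite pure simplicial complex, let $k\leq \dim X$ and let $\epsilon>0$.
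Then $X$ has the \emph{$\epsilon$-overlap property in $\R^k$} if every continuous map $X\to\R^k$ has a fibre which meets at least an $\epsilon$-fraction of the chambers (maximal simplices).
The members of a family are \emph{topological $k$-expanders} if one $\epsilon$ serves them all.
\end{dfn}

Arithmetic groups are the classical source of such families with bounded degree.
For maps which are affine on simplices, overlap was proved for quotients of $\tilde A_d$-buildings by Fox, Gromov, Lafforgue, Naor and Pach \cite{FGLNP}, and for general Bruhat-Tits buildings by Evra \cite{E}, in both cases over large residue fields.
For continuous maps it was proved for skeleta of building quotients in \cite{KKL} and \cite{EK}.
Over $\R$ one triangulates a compact locally symmetric manifold and passes to its congruence covers. These are $1$-expanders, by property $(\tau)$ \cite{Cl}.
With fibres measured by their volume, Bader and Sauer \cite{BS1} proved expansion for $k=2$ under property (T). Fr\c{a}czyk and Lowe \cite{FL} proved it for octonionic hyperbolic manifolds when $k=2$, and for compact quotients of $SL_n(\R)/SO(n)$ when $n$ is large in terms of $k$. See \cite{BS2} for further conjectures.

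These results raise the question whether the congruence covers of an irreducible compact locally symmetric manifold are topological $k$-expanders for every $k$ below their dimension.
We show that the answer is negative, both in rank one and in the presence of property (T). We know of no earlier counterexample.

Let $Y$ be the complex hyperbolic $d$-space, or the symmetric space of $SO(d,2)$. In both cases $\dim_\R Y=2d$.
A \emph{standard quotient} $X(N)$ is a compact quotient of $Y$ by the principal congruence subgroup of level $N$ attached to a hermitian or a quadratic form (see \S\ref{quot}).

\begin{thm}\label{main}
Let $X(N_0)$ be a standard quotient of complex dimension $d\geq 3$, and let $\epsilon,\rho>0$.
There exist a multiple $N$ of $N_0$ and a continuous map $f:X(N)\to\R^{d+2}$, such that the $\rho$-neighbourhood of every fibre of $f$ has volume at most $\epsilon\cdot\vol X(N)$.

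In particular, the congruence covers of $X(N_0)$, with the lifts of a fixed smooth triangulation, are not topological $k$-expanders for any $k\geq d+2$.
\end{thm}

The pull-back of $f$ to a finite cover of $X(N)$ satisfies the same bound, so the overlap constants tend to zero along every cofinal chain of levels. Restricting $f$ gives the same conclusion for the $k$-skeleta.

The proof uses the \emph{special divisors}, which are closed totally geodesic complex hypersurfaces. Its main step says that very few of them already satisfy the conclusion of the Lefschetz hyperplane theorem.

\begin{thm}\label{sparse}
Let $X(N_0)$ be as above, let $\ell$ be a prime and let $\delta>0$.
There exist a congruence cover $X$ and a finite union $A\subset X$ of special divisors, such that
\[
\vol_{2d-2}(A)\leq\delta\cdot\vol X \qquad\mbox{and}\qquad H_b(X,A;\F_\ell)=0 \quad\mbox{for all } b<d.
\]
\end{thm}

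The closest earlier statements that we know are the automorphic Lefschetz properties (see \cite{V,BC}), which detect complex cohomology by restricting to all the Hecke translates of a subvariety.

Let us outline the argument. Each fibre of $f$ will lie close to the union of a fixed sparse set with boundedly many balls and special divisors.
Obstruction theory produces such a map, provided that cycles of dimension at most $d-2$ in such a union can be filled, modulo the sparse set, inside a slightly larger union.
The usual Lefschetz theorem pushes these cycles into the divisors, and two difficulties remain.

First, the divisors have homology below their middle dimension.
By Scholze's vanishing theorem \cite{Sc}, as extended in \cite{Sh,HJ}, this homology forms a torsion Iwasawa module in the $\ell$-adic tower.
This makes its dimension small, whereas we need it to be carried by a small \emph{set}, made of whole divisors.
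We choose divisors which are, modulo $\ell$, suitably transverse to the characteristic variety of the module, and we show that almost all of them are redundant.
Induction on the dimension then gives Theorem \ref{sparse} for all intersections of divisors at once.

Second, the obstructions are integral, while the previous step treats one prime at a time.
Here we use that the problem may be pulled back to any further cover. The prime $2$ leaves an obstruction of finite odd order, and finitely many more primes remove it.

\subsection{Organization of the paper}
Section \ref{obs} gives a homological criterion for the existence of a map with small fibres.
Section \ref{quot} describes the standard quotients and their special divisors.
Section \ref{iwa} proves the redundancy statement for Iwasawa modules, combines it with Scholze's Theorem, and deduces the two theorems above.

\section{Small fibres and obstruction theory}\label{obs}
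Gromov's filling argument (\cite{G}, see also \cite{DKW}) finds a large fibre by filling cycles of \emph{high} dimension. The criterion below goes in the opposite direction, and uses fillings of cycles of \emph{low} dimension.

In this section $X$ is a closed oriented combinatorial $n$-manifold, $k$ satisfies $3\leq k\leq n\leq 2k-3$, and $u=n^2$.
Covers of $X$ carry the lifted triangulation. The \emph{transfer} sends a simplex to the sum of its lifts.

\begin{dfn}
A \emph{filling tower} consists of:
\begin{enumerate}
\item finite covers $X=X_0\leftarrow X_1\leftarrow\dots\leftarrow X_u$;
\item subcomplexes $A_r\subset X_r$, such that $A_{r+1}$ contains the preimage of $A_r$;
\item a finite set $\J$ and subcomplexes $E_0(v)\subset\dots\subset E_u(v)\subset X$ for $v\in\J$, such that the $E_0(v)$ cover $X$.
\end{enumerate}
For $I\subset\J$, let $E_r[I]$ be the preimage in $X_r$ of $\bigcup_{v\in I}E_r(v)$. We require that the transfer
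\begin{equation}\label{fill}
H_b(E_r[I]\cup A_r,A_r;\Z)\longrightarrow H_b(E_{r+1}[I]\cup A_{r+1},A_{r+1};\Z)
\end{equation}
vanishes for all $I$, all $r<u$ and all $b\leq n-k$.
\end{dfn}

\begin{pro}\label{criterion}
Given a filling tower, there is a continuous map $f:X_u\to\R^k$ with the following property.
For every $y\in\R^k$ there is $I\subset\J$ with $|I|\leq k^2(n+1)$, such that each point of $f^{-1}(y)$ lies in a simplex which meets $E_u[I]\cup A_u$.
\end{pro}

Away from $A_u$, the map will factor through a complex of dimension $k-1$, which we now define.
For $\emptyset\neq J\subset\J$, let $P(J)$ be the order complex of the poset
\[
\{I\subset\J \;:\; |I|\leq n+1,\ I\cap J\neq\emptyset\},
\]
and let $Q(J)$ be its $(k-1)$-skeleton. Both increase with $J$.
The map $I\mapsto I\cap J$ deformation retracts $P(J)$ onto the (subdivided) $n$-skeleton of the simplex on $J$. So $P(J)$ is $(n-1)$-connected.
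Write $C_p(J)$ and $Z_p(J)$ for its groups of integral $p$-chains and $p$-cycles. We get exact sequences of free abelian groups
\begin{equation}\label{resolution}
0\to Z_{p+1}(J)\to C_{p+1}(J)\to Z_p(J)\to 0 \qquad (1\leq p\leq n-1).
\end{equation}
The complex $Q(J)$ is homotopy equivalent to a wedge of $(k-1)$-spheres. Hence, by the theorems of Hurewicz, Freudenthal and Hilton, composition gives isomorphisms, natural in $J$,
\begin{equation}\label{stable}
\pi_i(Q(J))\cong Z_{k-1}(J)\otimes\pi_i(S^{k-1}) \qquad (i\leq 2k-4).
\end{equation}

For a simplex $\sigma$ of $X_r$ put $J_r(\sigma)=\{v\in\J:\sigma\subset E_r[\{v\}]\}$.
This set is not empty. It can only grow when we pass to a face of $\sigma$, or to a lift of $\sigma$ in $X_{r+1}$.
So a covariant functor $\mathcal G$, from nonempty subsets of $\J$ to abelian groups, defines chain complexes
\[
C_b(r;\mathcal G)=\bigoplus_{\sigma\subset X_r,\ \sigma\not\subset A_r,\ \dim\sigma=b}\mathcal G(J_r(\sigma)),
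\]
with the simplicial boundary, and transfers $C_*(r;\mathcal G)\to C_*(r+1;\mathcal G)$. Denote their homology by $H_b(r;\mathcal G)$.

\begin{lem}\label{efface}
Let $\pi$ be an abelian group, $p\geq1$, $0\leq b\leq n-k$ and $p+b\leq n-1$. If $r+2b+2\leq u$, then the transfer
$H_b(r;Z_p\otimes\pi)\to H_b(r+2b+2;Z_p\otimes\pi)$ is zero.
\end{lem}

\begin{proof}
A simplex $I_0\subset\dots\subset I_{p+1}$ of $P(\J)$ belongs to $P(J_r(\sigma))$ if and only if $\sigma\subset E_r[I_0]$. Therefore
\[
H_b(r;C_{p+1}\otimes\pi)=\bigoplus_{I_0\subset\dots\subset I_{p+1}}H_b(E_r[I_0]\cup A_r,A_r;\pi).
\]
By \eqref{fill} and the naturality of the universal coefficient sequence, two consecutive transfers kill this group.
Now use the long exact sequence of \eqref{resolution} and induct on $b$.
The boundary of a class in $H_b(r;Z_p\otimes\pi)$ lies in $H_{b-1}(r;Z_{p+1}\otimes\pi)$, so it dies after $2b$ transfers.
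At that point the class comes from $C_{p+1}\otimes\pi$, and two more transfers kill it.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Let $\sigma^*$ be the cell dual to $\sigma$, and let $X_r^*$ be the cell complex formed by the $\sigma^*$ with $\sigma\not\subset A_r$.
Call a map from a skeleton of $X_r^*$ to $Q(\J)$ \emph{carried} if it sends each $\sigma^*$ into $Q(J_r(\sigma))$.
The carrier of a cell contains the carriers of its faces, and a carried map on $X_r^*$ pulls back to a carried map on $X^*_{r+1}$.
Since the carriers are $(k-2)$-connected, a carried map exists on the $(k-1)$-skeleton of $X_0^*$.

Suppose that a carried map is given on the $i$-skeleton of $X_r^*$, where $k-1\leq i\leq n-1$, and put $b=n-i-1$.
Its obstruction cocycle assigns to each $(i+1)$-cell $\sigma^*$ an element of $\pi_i(Q(J_r(\sigma)))$.
As $i\leq 2k-4$, by \eqref{stable} this cocycle is a cycle in $C_b(r;Z_{k-1}\otimes\pi_i(S^{k-1}))$.
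Pulling the map back replaces the cycle by its transfer, so by Lemma \ref{efface} it becomes a boundary on $X^*_{r+2b+2}$.
Use a bounding chain to alter the map on the $i$-cells, inside their carriers. The obstruction cocycle is then zero, and the map extends to a carried map on the $(i+1)$-skeleton.
The whole process uses $\sum_{b=0}^{n-k}(2b+2)\leq u$ steps of the tower. We obtain a carried map $f_1:X_u^*\to Q(\J)$.

Let $f_2:Q(\J)\to\R^k$ be a generic map which is affine on simplices, and let $f$ be any continuous extension of $f_2f_1$ to $X_u$.
Fix $y\in\R^k$, and consider the simplices of $Q(\J)$ whose image contains $y$.
No $k+1$ of them are pairwise disjoint, because $k+1$ generic hyperplanes have no common point. So they are all met by a set of at most $k^2$ vertices.
These vertices are subsets of $\J$, and we let $I$ be their union.

Let $x\in f^{-1}(y)$ lie in the cell $\sigma^*$, and hence in a simplex containing $\sigma$.
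If $\sigma\not\subset A_u$, then $f_1(x)$ lies in a simplex of $Q(J_u(\sigma))$, and one vertex of that simplex is contained in $I$. Thus $I$ meets $J_u(\sigma)$, which means that $\sigma\subset E_u[I]$.
\end{proof}

\section{Standard quotients and their special divisors}\label{quot}
Let $F\neq\Q$ be a totally real number field, and let $d\geq3$.
In the \emph{orthogonal case} $F'=F$, and $U$ is a quadratic space over $F$ of signature $(d,2)$ at one real place.
In the \emph{unitary case} $F'$ is a totally imaginary quadratic extension of $F$, and $U$ is a hermitian space over $F'$ of signature $(d,1)$ at one real place of $F$.
In both cases $U$ is positive definite at the other real places, hence anisotropic.

Let $G$ be the restriction of scalars to $\Q$ of $SO(U)$, respectively $SU(U)$. Its symmetric space $Y$ consists of the negative planes, respectively the negative lines, at the distinguished place. It is an irreducible Hermitian symmetric space, with K\"ahler form $\omega$.
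Fix an $\mathcal O_{F'}$-lattice $L\subset U$ on which the form is integral.

\textbf{A standard quotient} is a manifold $X(N)=\Gamma(N)\backslash Y$, where $N\geq3$ and
\[
\Gamma(N)=\{\gamma\in G(\Q)\cap G(\R)^0 \;:\; (\gamma-1)L\subset NL\}.
\]
It is a smooth projective variety. Its congruence covers are the $X(N')$ with $N\mid N'$.
Let $X=\Gamma\backslash Y$ be a standard quotient. We need the following notions and facts.

\begin{enumerate}
\item\label{div} \textbf{Special divisors.}
Call $w\in U$ \emph{positive} if $\langle w,w\rangle$ is totally positive. Then $Y_w=\{z\in Y:z\perp w\}$ is a totally geodesic complex hypersurface, and its image $Z(w)\subset X$ is an irreducible divisor, called \emph{special}.
The \emph{density} of a finite union $A$ of special divisors is $\|A\|=\vol_{2d-2}(A)/\vol X$. It does not change under pull-back to a cover.
The $\rho$-neighbourhood of $A$ has volume at most $C(\rho)\|A\|\vol X$, where $C(\rho)$ depends only on $\rho$ and $Y$.

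\item\label{emb} \textbf{Embeddedness.}
Call $Z(w)$ \emph{embedded} if, for $\gamma\in\Gamma$, the condition $\gamma Y_w\cap Y_w\neq\emptyset$ implies $\gamma w=w$.
For large $N$, all the irreducible components of the preimage of $Z(w)$ in $X(N)$ are embedded.
Indeed, they are permuted transitively by $\Gamma$, so it is enough to treat the image of $Y_w$, and we may assume $w\in L$.
If $\gamma\in\Gamma(N)$ and $\gamma Y_w$ meets $Y_w$, then $w$ and $\gamma w$ span a totally positive definite space.
So all the conjugates of $\langle\gamma w-w,w\rangle\in N\mathcal O_{F'}$ are bounded in terms of $w$. For large $N$ this number is zero, and then $\gamma w-w$ is isotropic, hence zero.

\item\label{small} \textbf{Smallness.}
Let $Z(w)$ be embedded, with $w\in L$. The number of components of its preimage in $X(N)$ is at least the size of the image in $L/NL$ of the infinite set $\Gamma w$.
So the density of each component tends to $0$ as $N\to\infty$.

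\item\label{strata} \textbf{Strata.}
An \emph{arrangement} is a finite set of embedded special divisors. Its pull-back to a cover consists of the components of their preimages.
A \emph{stratum} is $X$ itself, or a connected component of an intersection of members. Dimensions of strata are complex dimensions.
A stratum has the form $\Gamma_W\backslash Y_W$. Here $W\subset U$ is totally positive definite, $Y_W=\bigcap_{0\neq w\in W}Y_w$, and $\Gamma_W=\Gamma\cap G_W(\Q)$, where $G_W$ is the group attached to $W^\perp$ as $G$ is to $U$.
A member either contains a given stratum $V$, or meets it in a disjoint union (possibly empty) of strata of dimension $\dim V-1$.

\item\label{normal} \textbf{Curvature.}
The normal bundle of an embedded special divisor $Z$ is a parallel summand of $TX|_Z$. The bisectional curvature of $Y$ is nonpositive, so $c_1(\mathcal O(Z))|_Z$ is represented by a semi-negative $(1,1)$-form.
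\end{enumerate}

\subsection{Ample sets of special divisors}
A finite set of special divisors is \emph{ample} if some combination of them with positive integer coefficients is an ample divisor. This is preserved by pull-back.
For a prime $\ell$ put $L_\ell=L\otimes\Z_\ell$. The \emph{type} of a vector of $L_\ell$ is its class in $L/\ell L$.
The next lemma adapts an averaging argument of Venkataramana \cite{V}.

\begin{lem}\label{ample}
Let $\ell$ divide the level of $X$, and let $t\in L/\ell L$. There is an ample set of special divisors $Z(w)\subset X$, in which all the vectors $w$ lie in $U\cap L_\ell$ and have type $t$.
\end{lem}

\begin{proof}
Adding a large multiple of a positive vector of $\ell L$ to a representative of $t$, we find a positive $w\in L$ of type $t$.
Let $\Delta$ be the group of $g\in G(\Q)\cap G(\R)^0$ with $(g-1)L_\ell\subset\ell L_\ell$.
It contains $\Gamma$, it preserves types, and it is dense in $G(\R)^0$ by weak approximation \cite[Chapter 7]{PR}.

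Let $\mathcal H$ be the space of real harmonic $(1,1)$-forms on $Y$ which are invariant under some finite index subgroup of $\Gamma$, with the $L^2$ inner product normalized by the volume.
The group $\Delta$ acts on $\mathcal H$ by isometries. The orthogonal projection $P$ onto $\mathcal H^\Gamma=H^{1,1}(X;\R)$ is given by averaging over $\Gamma$.
Let $\eta\in\mathcal H^\Gamma$ be dual to $Z(w)$. For $g\in\Delta$, the form $P(g\eta)$ is dual to a positive rational combination of divisors $Z(g'w)$ with $g'\in\Delta$.

Let $\mathcal C$ be the closed convex hull of the forms $P(g\eta)$. Each map $P\circ g$ preserves $\mathcal C$, and $\langle\cdot,\omega\rangle$ is a positive constant on $\mathcal C$.
Let $\xi$ be the unique element of least norm in $\mathcal C$. From $\|P(g\xi)\|\leq\|g\xi\|=\|\xi\|$ we get $g\xi=P(g\xi)=\xi$.
So $\xi$ is invariant under $G(\R)^0$, and is therefore a positive multiple of $\omega$.
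Since the K\"ahler cone is open, it contains a rational convex combination of the $P(g\eta)$. The claim follows from Kodaira's embedding theorem.
\end{proof}

\begin{lem}\label{lefschetz}
Let $\D$ be an ample arrangement on $X$.\\
1) Let $V$ be a stratum of dimension $m$ of an arrangement containing $\D$. Let $S$ be a union of members which includes all the members of $\D$ not containing $V$. Then $H_b(V,V\cap S)=0$ for $b<m$, with any coefficients.\\
2) There is $\rho_0$ with the following property. Let $X'$ be a finite cover of $X$, and let $|\D|$ be the preimage of the union of $\D$. Triangulate $X'$ by lifting a fixed triangulation of $X$ in which the union of $\D$ is a subcomplex.
If $B\subset B^+$ are subcomplexes of $X'$ and $B^+$ contains the $\rho_0$-neighbourhood of $B$, then
\[
H_b(B,B\cap|\D|;\Z)\longrightarrow H_b(B^+,B^+\cap|\D|;\Z)
\]
is zero for $b<d$.
\end{lem}

\begin{proof}
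1) Restrict an ample combination of $\D$ to $V$. By property \ref{normal}, the members containing $V$ contribute a semi-negative class, so the remaining members cut out an ample divisor of $V$.
Its complement is affine, and stays affine (or becomes empty) when further members are removed.
So $H_b(V,V\cap S)\cong H^{2m-b}(V\setminus S)=0$ for $b<m$, by the Andreotti-Frankel theorem \cite[\S7]{Mi}.

2) By the Lefschetz theorem \cite[\S7]{Mi}, the pair $(X,\bigcup\D)$ is $(d-1)$-connected.
So the $(d-1)$-skeleton of $X$ can be moved into $\bigcup\D$ by a homotopy which fixes the points of $\bigcup\D$.
This homotopy lifts to $Y$, where by cocompactness its tracks have diameter at most some $\rho_0$. Its lift to $X'$ proves the claim.
\end{proof}

\section{Sparse divisors and Scholze's Theorem}\label{iwa}
Fix a prime $\ell$. In this section homology has coefficients in $\F_\ell$ unless others are shown, and $H_b(W,A)$ abbreviates $H_b(W,W\cap A)$.

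\subsection{Good unions of divisors}

\begin{dfn}
A union $A$ of members of an arrangement is \emph{$m$-good} if $H_b(V,A)=0$ for every stratum $V$ with $\dim V\leq m$ and every $b<\dim V$.
\end{dfn}

Every union is $0$-good. Our aim is a $d$-good union of small density.

Let $V$ be a stratum of dimension $m$, let $\B$ be a set of members not containing $V$, and let $S=\bigcup\B$. For $\sigma\subset\B$ write $Z_\sigma=\bigcap_{Z\in\sigma}Z$.
There is a Mayer-Vietoris spectral sequence
\begin{equation}\label{MV}
E^1_{a,c}=\bigoplus_{\sigma\subset\B,\ |\sigma|=a+1}H_c(V\cap Z_\sigma,A)\ \Longrightarrow\ H_{a+c}(V\cap S,A).
\end{equation}
The components of $V\cap Z_\sigma$ are strata, of dimensions between $m-1-a$ and $m-1$.

\begin{lem}\label{good}
1) Suppose that a compact polyhedral pair has no homology in degrees $b<c$. Then the same holds for any Galois cover of it whose group is an $\ell$-group, and the covering map is onto on $H_c$.\\
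2) Let $V$ and $S$ be as above and let $A$ be $(m-1)$-good. Then $E^1_{a,c}=0$ for $a+c<m-1$, and $H_b(V\cap S,A)=0$ for $b<m-1$.
The map $H_b(V,A)\to H_b(V,A\cup S)$ is bijective for $b<m-1$ and onto for $b=m-1$.\\
3) An $m$-good union remains $m$-good when members are added to it, and when it is pulled back to a congruence cover of $\ell$-power degree.
\end{lem}

\begin{proof}
1) The group algebra of an $\ell$-group over $\F_\ell$, and its augmentation ideal, are iterated extensions of the trivial module. Apply the long exact sequences of homology with local coefficients.

2) The first two claims follow from the bounds on the dimensions in \eqref{MV}. The last follows from the exact sequence
\begin{equation}\label{triple}
H_b(V\cap S,A)\to H_b(V,A)\to H_b(V,A\cup S)\to H_{b-1}(V\cap S,A).
\end{equation}

3) This follows from 2) and 1), since a stratum which is contained in the union has no relative homology at all.
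\end{proof}

\subsection{Iwasawa modules}
Let $\g=\{\xi\in\mathrm{Lie}\,G(\Q_\ell):\xi L_\ell\subset L_\ell\}$. The space $\bar\g=\g/\ell\g$ acts faithfully on $L/\ell L$; let $D$ be its dimension.
Fix $a\geq2$, and for $s\geq0$ put
\[
q=\ell^s,\qquad K_s=\exp(\ell^{a+s}\g),\qquad \Lambda_s=\F_\ell[[K_s]],\qquad K=K_0,\qquad\Lambda=\Lambda_0.
\]
Thus $K_s$ is the congruence subgroup of level $\ell^{a+s}$ in $G(\Q_\ell)$, and is a uniform pro-$\ell$ group.
We recall some standard facts (see \cite[Chapter 7]{DDMS} and \cite[Chapters II, III]{LO}).

The ring $\Lambda$ is a local Noetherian domain, complete for the filtration by the powers of its maximal ideal $\mathfrak m$.
Its graded ring is the polynomial ring $\Sy=\mathrm{Sym}(\bar\g)$, where the class of $\xi\in\g$ is that of $\exp(\ell^a\xi)-1$ in $\mathfrak m/\mathfrak m^2$.
The filtration induced on $\Lambda_s$ is the analogous one with degrees multiplied by $q$, and its graded ring is the ring $\Sy^q$ of $q$-th powers.
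The identification of $\gr\Lambda_s$ with $\Sy$, obtained on replacing $a$ by $a+s$, is the Frobenius $\Sy\cong\Sy^q$. So the spectra of all these graded rings are identified compatibly.

A finitely generated $\Lambda_s$-module $M$ has good filtrations. The support $\Ch(M)\subset\mathrm{Spec}\,\Sy$ of $\gr M$ does not depend on the choice. It is a proper subset if and only if $M$ is torsion, and it is empty only for $M=0$.
Let $\p\subset\Sy$ be a prime, with residue field $\kappa$ of transcendence degree $e$. Let $\len_s(M)$ be the length of $(\gr M)_\p$ over $(\Sy^q)_\p$.
Among the modules for which it is finite, this length is independent of the good filtration and additive in exact sequences.

A good filtration over $\Lambda$ is also good over $\Lambda_s$. So restriction to $\Lambda_s$ does not change $\Ch(M)$, and
\begin{equation}\label{restrict}
\len_s(M)=[\kappa:\kappa^q]\cdot\len_0(M)=q^e\len_0(M).
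\end{equation}
Since conjugation by $g\in K$ acts trivially on $\Sy$, we also have $\len_s(gR)=\len_s(R)$ for every $\Lambda_s$-submodule $R\subset M$.

Let $\V$ be a formal disjoint union of finitely many $K$-orbits in $L_\ell$, with a finite $K$-invariant measure $\nu$. Let $\V_t$ be its set of points of type $t$.
The following is the redundancy statement mentioned in the introduction.

\begin{pro}\label{sampling}
Let $M$ be a finitely generated torsion $\Lambda$-module. Suppose that a closed subgroup $M(\Sigma)\subset M$ is given for every subset $\Sigma\subset\V$, such that:\\
(i) $M(\Sigma)$ increases with $\Sigma$, and $M(g\Sigma)=gM(\Sigma)$ for $g\in K$;\\
(ii) for every type $t$ there is a finite set $\Phi_t\subset\V_t$ such that $M(\Phi_t)$ generates $M$ over $\Lambda$.\\
Then for every $\delta>0$ there exist $s$ and a $K_s$-stable set $\Sigma\subset\V$, with $\nu(\Sigma)<\delta$ and $M(\Sigma)=M$.
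\end{pro}

We shall remove one component of $\Ch(M)$ at a time. The comparison of $\Sy$ with $\Sy^q$ by means of differentials is in the spirit of \cite{AWZ}.

Let $\p$ be the generic point of a component of $\Ch(M)$. As $M$ is torsion, $e<D$.
So the kernel $\mathcal N$ of the surjection
\[
\bar\g\otimes\kappa\longrightarrow\Omega_{\kappa/\F_\ell},\qquad \xi\longmapsto d\xi,
\]
has dimension $D-e>0$.
The spaces $\mathfrak a_t=\{\xi\in\bar\g:\xi t=0\}$ have zero intersection. Hence we can fix a type $t$ with
\begin{equation}\label{transverse}
\mathcal N\not\subset\mathfrak a_t\otimes\kappa .
\end{equation}

\begin{lem}\label{component}
Let $z\in M$, let $\Phi\subset\V_t$ be finite and let $\delta>0$.
There exist $s$ and a $K_s$-stable set $\Sigma\subset\V$ with $\nu(\Sigma)<\delta$, such that the closed span $R$ of $\{gz:g\in K,\ g\Phi\subset\Sigma\}$ satisfies $\len_s(\Lambda z/R)=0$.
\end{lem}

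\begin{proof}
Put $C=\Lambda z$ and $\mu=\len_0(C)$. We may assume that $\mu>0$ and $\Phi\neq\emptyset$.

Suppose first that $\Phi=\{w\}$. The stabilizer of $w$ in $K$ is $H=\exp(\ell^a\h)$, where $\h=\{\xi\in\g:\xi w=0\}$ is a direct summand of $\g$.
Its reduction $\bar\h$ lies in $\mathfrak a_t$, so $h=\dim\bar\h<D$. The number of $K_s$-orbits in $Kw$ is $q^{D-h}$. Put
\[
C_1=\sum_{x\in H}\Lambda_s\,xz,\qquad \theta=\mu^{-1}q^{h+1-D}.
\]
For $g\in K$, the module $gC_1$ is the closed span of the $g'z$ with $g'w\in K_sgw$.

\emph{Step 1. For every $\Lambda$-submodule $R\subset C$,}
\begin{equation}\label{gain}
\len_s\big((C_1+R)/R\big)\geq\theta\cdot\len_s(C/R).
\end{equation}
We may assume that the right side is not zero. With the $\mathfrak m$-adic filtration, $\gr(C/R)$ is then a cyclic $\Sy$-module, generated by the symbol of $z$, which maps onto $\Sy/\p$.
Give $(C_1+R)/R$ the induced filtration. Since $C_1$ contains $z$ and is stable under $\Lambda_s$ and $H$, the image of its graded module in $\Sy/\p$ contains the image of the ring $\Sy^q[\bar\h]$.
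So the left side of \eqref{gain} is at least $[\kappa^q(\bar\h):\kappa^q]$.

By \eqref{transverse}, the differentials of the elements of $\bar\h$ span a subspace of $\Omega_{\kappa/\F_\ell}$ of dimension
\[
j=\dim(\bar\h\otimes\kappa+\mathcal N)-(D-e)\geq h+1-D+e.
\]
Elements with independent differentials are part of an $\ell$-basis of $\kappa$ \cite[\S26]{Ma}, so their monomials with exponents less than $q$ are linearly independent over $\kappa^q$.
Thus the left side of \eqref{gain} is at least $q^j\geq\theta\mu q^e$. By \eqref{restrict}, $\len_s(C/R)\leq\mu q^e$, and \eqref{gain} follows.

\emph{Step 2. The same holds on average for every $\Lambda_s$-submodule.}
This is an argument of Harder-Narasimhan type. For a $\Lambda_s$-submodule $R\subset C$ define
\[
\psi(R)=\frac{1}{[K:K_s]}\sum_{g\in K/K_s}\len_s\big((gC_1+R)/R\big)-\theta\cdot\len_s(C/R).
\]
The function $\psi$ is $K$-invariant and takes finitely many values.
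The additivity of the length, and the inclusion $gC_1+(R\cap R')\subset(gC_1+R)\cap(gC_1+R')$, give
\[
\psi(R+R')+\psi(R\cap R')\leq\psi(R)+\psi(R').
\]
So a sum of two minimizers of $\psi$ is a minimizer. As $C$ is Noetherian, there is a largest minimizer, and it is $K$-stable.
By Step 1, $\psi$ is nonnegative there. Hence $\psi\geq0$ everywhere.

\emph{Step 3. Choice of the orbits.}
By Step 2, for every $R$ some $g$ satisfies $\len_s(C/(R+gC_1))\leq(1-\theta)\len_s(C/R)$.
Starting from $R=0$, we reach length zero after at most $\lceil\theta^{-1}\log(2\mu q^e)\rceil$ choices of $g$.
Let $\Sigma$ be the union of the corresponding orbits $K_sgw$. Then
\[
\nu(\Sigma)\leq\nu(Kw)\cdot q^{h-D}\lceil\theta^{-1}\log(2\mu q^e)\rceil\leq\nu(Kw)\cdot\frac{\mu\log(2\mu q^e)+1}{q},
\]
which is less than $\delta$ for large $s$. This settles the case $|\Phi|=1$.

In general we induct on $|\Phi|$, for all values of $a$ at once. Write $\Phi=\{w\}\sqcup\Phi'$.
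The first case gives $s$, a $K_s$-stable set $\Sigma_0$ with $\nu(\Sigma_0)<\delta/2$, and finitely many $g_i\in K$, such that $g_iw\in\Sigma_0$ and $C/\sum_i\Lambda_sg_iz$ has length zero.
Apply the induction hypothesis to the group $K_s$, the element $g_iz$ and the set $g_i\Phi'$, with the same $\p$ and $t$. We get sets $\Sigma_i$, which we may take of total measure less than $\delta/2$.
If $g\in K_s$ and $gg_i\Phi'\subset\Sigma_i$, then $gg_i\Phi\subset\Sigma_0\cup\Sigma_i$.
By \eqref{restrict}, having length zero does not depend on the level. So $\Sigma_0\cup\bigcup_i\Sigma_i$ has the required property.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sampling}]
We use Noetherian induction on $\Ch(M)$, for all values of $a$ at once. The case $M=0$ is trivial.
Otherwise choose $\p$ and $t$ as above, and finitely many generators $z\in M(\Phi_t)$ of $M$.
Apply Lemma \ref{component} to each of them with $\Phi=\Phi_t$, and let $\Sigma$ be the union of the resulting sets. We may assume that $\nu(\Sigma)<\delta/2$ and that $\Sigma$ is $K_s$-stable.
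By (i), $M(\Sigma)$ is a $\Lambda_s$-submodule, and it contains $gz$ whenever $g\Phi_t\subset\Sigma$.
So $M'=M/M(\Sigma)$ has $\p\notin\Ch(M')$, and $\Ch(M')$ is a proper closed subset of $\Ch(M)$.

Let $M'(\Sigma')$ be the image of $M(\Sigma')$ in $M'$. These subgroups satisfy (i) for the group $K_s$.
They also satisfy (ii), with $\Phi_t$ replaced by the union of its translates under a set of representatives of $K/K_s$.
By induction there is a set $\Sigma'$, stable under an open subgroup, with $\nu(\Sigma')<\delta/2$ and $M'(\Sigma')=M'$. Then $M(\Sigma\cup\Sigma')=M$.
\end{proof}

\subsection{Scholze's Theorem}
By strong approximation \cite[Chapter 7]{PR}, the closure of $\Gamma(N)$ in $G(\Q_\ell)$ is open.
So after multiplying the level of $X=\Gamma\backslash Y$ by a large power of $\ell$, we may assume that $\Gamma$ is a dense subgroup of $K$, for a suitable $a$.
We then say that $X$ is \emph{deep at $\ell$}. In this case $X_s=(\Gamma\cap K_s)\backslash Y$ is a congruence cover of $X$ with group $K/K_s$, and is again deep at $\ell$.

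For $W\subset X$ let $W_s$ be its full preimage in $X_s$. The \emph{completed homology} \cite{CE} of a pair of subpolyhedra is
\[
\tH_b(W,A)=\varprojlim_s H_b(W_s,A_s).
\]
It is the homology of a bounded complex of finitely generated free $\Lambda$-modules, whose $K_s$-coinvariants compute $H_*(W_s,A_s)$.
Hence it is finitely generated. If it vanishes in all degrees $b<c$, then $H_c(W_s,A_s)$ is the module of $K_s$-coinvariants of $\tH_c(W,A)$.

The following vanishing theorem, conjectured by Calegari and Emerton, is due to Scholze \cite{Sc} in the Hodge type case. It was extended by Shen \cite{Sh} and by Hansen and Johansson.

\begin{thm}[{\cite[Theorem 1.4 and Conjecture 1.3(2)]{HJ}}]\label{scholze}
Let $G'$ be a semisimple group over $\Q$ whose symmetric space is Hermitian, of complex dimension $m$, and defines a connected Shimura datum of pre-abelian type.
Fix a level $K^\ell$ away from $\ell$, and let $X_{K^\ell K_\ell}$ be the associated locally symmetric spaces.
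Then $\varprojlim_{K_\ell}H_b(X_{K^\ell K_\ell};\Z_\ell)$ is zero for $b>m$, and has no $\ell$-torsion for $b=m$.
\end{thm}

\begin{cor}\label{torsion}
Let $X$ be deep at $\ell$, let $V$ be a stratum of dimension $m$ of an arrangement, and let $A$ be a union of members. Then $\tH_b(V,A)$ is a torsion $\Lambda$-module for $b<m$.
\end{cor}

\begin{proof}
Let $m\geq1$, and suppose first that $A=\emptyset$.
The group $G_W$ of property \ref{strata} is, over $\R$, the product of $SU(m,1)$ or $SO(m,2)$ with a compact group, and its Shimura datum is of abelian type \cite[\S2.3]{De}.
By Theorem \ref{scholze} and the Bockstein sequence, the inverse limit of $H_b(\cdot\,;\F_\ell)$ over the $\ell$-adic tower of $G_W$ vanishes for $b>m$.
As these groups are finite, the transition maps vanish once the two levels are far enough apart.
The group $K$ permutes the components of $V_s$ transitively, and one of them is $(\Gamma_W\cap K_s)\backslash Y_W$. Hence $\tH_b(V)=0$ for $b>m$.
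By Poincar\'e duality over the skew field of fractions of $\Lambda$, the modules $\tH_b(V)$ and $\tH_{2m-b}(V)$ have the same rank. So $\tH_b(V)$ is torsion for $b<m$.

In general we may assume that $V\not\subset A$. The completed, absolute form of \eqref{MV} shows that $\tH_b(V\cap A)$ is torsion for $b<m-1$. Now use the exact sequence of the pair.
\end{proof}

\subsection{Proofs}
We first prove a stronger form of Theorem \ref{sparse}; that theorem is the statement about the top stratum. We then pass to integer coefficients, and finally build a filling tower.

\begin{thm}\label{all-strata}
Let $X$ be a standard quotient with a finite set of special divisors, let $\ell$ be a prime and let $\delta>0$.
There exist a congruence cover of $X$, an arrangement on it which contains all the irreducible components of the preimages of the given divisors, and a $d$-good union $A$ of its members with $\|A\|<\delta$.
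\end{thm}

\begin{proof}
Make the level divisible by $\ell$. For each type $t$ add to the given divisors an ample set $\D_t$ of type $t$, from Lemma \ref{ample}.
After passing to a further cover, $X$ is deep at $\ell$ and all these divisors pull back to an arrangement $\A$.

We show that if $A$ is $(m-1)$-good, then on some $X_s$ one gets an $m$-good union by adding to $A_s$ members of arbitrarily small total density.
Types and ampleness are preserved when $X$ is replaced by $X_s$. So the theorem follows by starting from $A=\emptyset$ and taking $m=1,\dots,d$.
By Lemma \ref{good} we may treat each of the finitely many $m$-dimensional strata $V\subset X$ separately, and then take the union of the added members at a common level.

By Lemma \ref{good}, $A_s$ is $(m-1)$-good. Lemmas \ref{good}(2) and \ref{lefschetz}(1) show that $H_b(V_s,A')=0$ for $b<m-1$, for every $(m-1)$-good union $A'$ on $X_s$. So only the degree $m-1$ remains. Put
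\[
M_s=H_{m-1}(V_s,A_s),\qquad M=\varprojlim M_s .
\]
Then $M\to M_s$ is onto, $M_0=M/\mathfrak mM$, and $M$ is torsion by Corollary \ref{torsion}.

Let $\B_t$ be the set of members of $\D_t$ which do not contain $V$. Write each of them as $Z(w)$ with $w$ of type $t$.
Let $\V$ be the disjoint union of the orbits $Kw$, over all $t$ and all members of $\B_t$. Give $Kw$ the invariant measure of total mass $\|Z(w)\|$.
For $\Sigma\subset\V$, let $S_s(\Sigma)\subset X_s$ be the union of the divisors $Z(\gamma w)$ with $\gamma\in\Gamma$ and $\gamma w\in K_s\Sigma$.
Since $K$ is transitive on the components above $Z(w)$, we have $\|S_s(\Sigma)\|\leq\nu(\Sigma)$ when $\Sigma$ is $K_s$-stable. Define
\[
M_s(\Sigma)=\ker\big(M_s\to H_{m-1}(V_s,A_s\cup S_s(\Sigma))\big),\qquad M(\Sigma)=\varprojlim M_s(\Sigma).
\]
Condition (i) of Proposition \ref{sampling} is clear.

To check (ii), fix $t$ and put $S=\bigcup\B_t$.
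For each nonempty $\sigma\subset\B_t$ and each component of $V\cap Z_\sigma$, choose a point of $Y$ above that component. For each $Z(w)\in\sigma$, let $Y_{\gamma w}$ be its lift through this point.
Let $\Phi_t$ be the finite set of all the vectors $\gamma w$ obtained in this way.
We claim that for every $s$ the map
\begin{equation}\label{onto}
H_{m-1}(V_s\cap S_s(\Phi_t),A_s)\longrightarrow H_{m-1}(V\cap S,A)
\end{equation}
is onto. Distinct divisors above the same member are disjoint, so the covering induces a map between the spectral sequences \eqref{MV} of the two sides.
By the choice of $\Phi_t$, each component of each $V\cap Z_\sigma$ is covered by a stratum which occurs upstairs in the same column.
By Lemma \ref{good}(1), the map on $E^1$ is therefore onto in total degree $m-1$.
Both $E^1$ pages vanish in smaller total degrees, so in total degree $m-1$ each $E^\infty$ term is a quotient of the corresponding $E^1$ term. This proves the claim.

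By \eqref{triple} and Lemma \ref{lefschetz}(1), the target of \eqref{onto} maps onto $M_0$. The image of its source in $M_s$ is $M_s(\Phi_t)$.
So $M_s(\Phi_t)\to M_0$ is onto for all $s$. As these groups are finite, $M(\Phi_t)\to M_0$ is onto as well, and (ii) follows from Nakayama's lemma.

Proposition \ref{sampling} now gives a $K_s$-stable set $\Sigma$, of measure as small as we wish, with $M(\Sigma)=M$.
The map $M_s\to H_{m-1}(V_s,A_s\cup S_s(\Sigma))$ is then zero. It is also onto, by Lemma \ref{good}(2). So its target vanishes, as required.
\end{proof}

\begin{cor}\label{integral}
Let $X$ be a standard quotient, $\D$ an arrangement on $X$, $A$ a finite union of special divisors, and $\delta>0$.
There exist a congruence cover $X'$ and a finite union $A'\subset X'$ of special divisors, containing the preimage of $A$ and with $\|A'\|\leq\|A\|+\delta$, such that the following holds.
For every union $S$ of members of $\D$, with preimage $S'\subset X'$, the transfer
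\[
H_b(S,A;\Z)\longrightarrow H_b(S',A';\Z)
\]
is zero for $b\leq d-2$.
\end{cor}

\begin{proof}
For a prime $\ell$, apply Theorem \ref{all-strata} to $\D$ together with the components of $A$, and add the preimage of $A$ to the resulting union.
We get a cover $X^{(\ell)}$ and a $d$-good union $A^{(\ell)}$, whose density exceeds $\|A\|$ by as little as we wish.
Let $S^{(\ell)}$ be the preimage of $S$. Lemma \ref{good}(2), applied to the stratum $X^{(\ell)}$, gives $H_b(S^{(\ell)},A^{(\ell)};\F_\ell)=0$ for $b\leq d-2$.
So in these degrees, and for all $S$, the groups $H_b(S^{(\ell)},A^{(\ell)};\Z)$ are killed by one integer $c_\ell$ prime to $\ell$.

Do this first for $\ell=2$, adding density at most $\delta/2$. Then do it for each prime $\ell$ dividing $c_2$, adding density at most $\delta/2$ in total.
Let $X'$ be a common congruence cover of these $X^{(\ell)}$, and let $A'$ be the union of the preimages of the $A^{(\ell)}$.
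The transfer to $X'$ factors through each $X^{(\ell)}$. So its image is killed by $c_2$ and by every $c_\ell$ with $\ell\mid c_2$, and these integers have no common factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $n=2d$, $k=d+2$ and $u=n^2$. Then $3\leq k\leq n\leq 2k-3$.
By Lemma \ref{ample} and property \ref{emb}, after raising $N_0$ we may assume that $X(N_0)$ carries an ample arrangement $\D$. We keep the notation $\D$ and $|\D|$ on all covers.
Fix a subanalytic triangulation of $X(N_0)$ in which the members of $\D$ are subcomplexes, and whose simplices lift to sets of diameter at most $1$. Let $\rho_0$ be as in Lemma \ref{lefschetz}(2).

Let $X_0$ be a congruence cover and let $\J$ be its set of vertices.
For $v\in\J$, let $B_r(v)$ be the union of the closed simplices which meet the closed ball of radius $r(\rho_0+1)$ about $v$.
Let $S_r(v)$ be the union of the members of $\D$ which meet $B_r(v)$, and put
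\[
E_r(v)=B_r(v)\cup S_r(v).
\]
The diameter of $B_u(v)$ and the number of divisors in $S_u(v)$ are bounded independently of $X_0$ and $v$.
So by properties \ref{div} and \ref{small} we can choose $X_0$ such that the $(\rho+1)$-neighbourhood of each $E_u(v)$ has volume at most
\begin{equation}\label{piece}
\frac{\epsilon}{2k^2(n+1)}\vol X_0 .
\end{equation}

Starting from $A_0=\emptyset$, apply Corollary \ref{integral} $u$ times. We get congruence covers $X_0\leftarrow\dots\leftarrow X_u$ and unions of special divisors $A_r\subset X_r$; the subscripts now refer to this tower.
We take the added densities so small that $C(\rho+1)\|A_u\|\leq\epsilon/2$. Put $A_r^\circ=A_r\cap|\D|$.

We claim that these data, with the sets $A_r^\circ$, satisfy \eqref{fill}. Fix $I$, $r$ and $b\leq n-k=d-2$.
Let $B$ and $S$ be the preimages in $X_r$ of $\bigcup_{v\in I}B_r(v)$ and $\bigcup_{v\in I}S_r(v)$. Define $B^+,S^+\subset X_r$ in the same way from $B_{r+1}(v)$ and $S_{r+1}(v)$.
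Since $B\cap(S\cup A_r^\circ)=B\cap|\D|$, excision gives
\[
H_b(B\cup S\cup A_r^\circ,\ S\cup A_r^\circ;\Z)\cong H_b(B,B\cap|\D|;\Z),
\]
and likewise for $B^+$ and $S^+$. By Lemma \ref{lefschetz}(2), the first of these two groups maps to zero in the second.
Hence the image of $H_b(B\cup S\cup A_r^\circ,A_r^\circ;\Z)$ in $H_b(B^+\cup S^+\cup A_r^\circ,A_r^\circ;\Z)$ lies in the image of
\[
H_b(S^+\cup A_r^\circ,A_r^\circ;\Z)\cong H_b(S^+,A_r;\Z).
\]
By Corollary \ref{integral}, the transfer to $X_{r+1}$ kills the last group. This proves the claim.

All the sets involved are subanalytic. Choose a subanalytic triangulation of $X_0$, refining the given one, which is compatible with the images in $X_0$ of the intersections of the $A_r^\circ$ with the lifted simplices.
It is a combinatorial triangulation \cite{SY}, and the $A_r^\circ$ are subcomplexes of its lifts. So we have a filling tower.

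Let $f:X_u\to\R^{d+2}$ be the map of Proposition \ref{criterion}. Every fibre lies within distance $1$ of $E_u[I]\cup A_u$, for some $I$ with $|I|\leq k^2(n+1)$.
By \eqref{piece} and the bound on $\|A_u\|$, its $\rho$-neighbourhood has volume at most $\epsilon\cdot\vol X_u$.

For the last assertion, take $\rho$ larger than the diameters of the lifts to $Y$ of the chambers of the given smooth triangulation.
A chamber which meets a fibre then lies in its $\rho$-neighbourhood. The volumes of the chambers are bounded above and below, so each fibre meets an $O(\epsilon)$-fraction of them.
For $k>d+2$, compose $f$ with the inclusion $\R^{d+2}\subset\R^k$.
\end{proof}

\begin{rem}
Theorem \ref{main} measures a fibre by the simplices it meets, or by the volume of its neighbourhood. We do not bound the Hausdorff measure of the fibres, and we obtain no rate of decay.
The argument stops at $k=d+2$, because the case $k=d+1$ involves the middle homology of the divisors, where Corollary \ref{torsion} does not apply.
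We do not know whether $d+2$ is the exact threshold.
\end{rem}

\end{document}
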